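\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remar}[prop]{Remark}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\AAA}{{\mathcal A}}
\newcommand{\LLL}{{\mathcal L}}
\newcommand{\EEE}{{\mathcal E}}
\newcommand{\FFF}{{\mathcal F}}
\newcommand{\GGG}{{\mathcal G}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
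\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\spin}{\mathrm{spin}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\length}{length}

\begin{document}
\title[Paramodularity of a family of Calabi-Yau threefolds]{Paramodularity of the Calabi-Yau threefolds of Golyshev and van Straten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth rational fibre $Y_t$ in the Golyshev-van Straten family of Calabi-Yau threefolds is paramodular. Its $L$-function is the spin $L$-function of a Siegel newform of genus $2$, weight $3$ and paramodular level, which is not a lift.

The case $t=-1$, of level $79$, is a conjecture of Golyshev and van Straten, which Dummigan and Tornar\'ia proved modulo $5$.
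\end{abstract}

\maketitle

\section{Background and motivation}
Consider the pencils of elliptic curves
$$E_{A,s}:\ y^2+(1+s)xy+sy=x^3+sx^2,\qquad E_{L,z}:\ y^2+xy+zy=x^3+zx^2,$$
with discriminants $-s^5(s^2+11s-1)$ and $z^4(1-16z)$. The first is the Ap\'ery family, on which $(0,0)$ has order $5$. The second is isogenous to a Legendre family, and on it $(0,0)$ has order $4$. Golyshev and van Straten \cite[Theorem 2.5]{GvS} resolve the singularities of the threefold over the $s$-line with fibres $E_{A,s}\times E_{L,t/s}$. For each $t\in\Q^\times$ this gives a smooth projective Calabi-Yau threefold $Y_t/\Q$, whose $H^3$ has Hodge numbers $(1,1,1,1)$.

Put $F=\Q(\sqrt5)$, $u=\frac{-11+5\sqrt5}{2}$ and $E=E_{L,t/u}$. The $5$-torsion point on $E_A$ leads to an isomorphism of Galois modules \cite[Theorem 2.12]{GvS}
\begin{equation}\label{cong}
H^3(Y_t\otimes\Qbar,\FF_5)\simeq \Ind_F^{\Q}H^1(E\otimes\Qbar,\FF_5).
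\end{equation}

The fibre $\mathbf Y_{79}:=Y_{-1}$ has received the most attention. Up to scaling, the space $S_3(K(79))$ of weight $3$ paramodular cusp forms of level $79$ contains exactly one eigenform $F_{79}$ that is not a Gritsenko lift \cite[Example 8.3]{PY}. Golyshev and van Straten conjectured that $L(\mathbf Y_{79},s)=L(s,F_{79},\spin)$. Dummigan and Tornar\'ia \cite[Corollary 1.3]{DT} showed that the two mod-$5$ Galois representations agree, by combining \eqref{cong} with two congruences that they established by computer. They also report numerical evidence for $t=1$. We prove the conjecture, and its analogue for every $t$.

\begin{thm}\label{main}
Let $t=a/b$ be a non-zero rational number, in lowest terms. The Galois representation $H^3(Y_t\otimes\Qbar,\Q_5)$ is absolutely irreducible over every number field. There is a paramodular newform $\FFF_t\in S_3(K(N_t))$, of general type, such that for every prime $\ell$ the semisimplification of $H^3(Y_t\otimes\Qbar,\Qbar_\ell)$ is isomorphic to $\rho_{\FFF_t,\ell}$. In particular
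$$L(Y_t,s)=L(s,\FFF_t,\spin),$$
with all Euler factors included.

Let $D=b^2-176ab-256a^2$. Except when $p=2$ and $b$ is even, the exponent of $p$ in $N_t$ is $0$ if $p\nmid abD$, and is otherwise as follows.
\begin{center}
\begin{tabular}{c|c|c|c|c}
$p\mid a$ & $p\mid b$, $v_p(b)$ even & $v_p(b)$ odd & $p\mid D$, $p\neq5$ & $p\mid D$, $p=5$\\ \hline
$3$&$2$&$4$&$1$&$2$
\end{tabular}
\end{center}
\end{thm}

Here $L(Y_t,s)$ is the $L$-function of the semisimplified compatible system. The level $N_t$ is always its conductor, but we do not compute $v_2(N_t)$ for even $b$.

\begin{cor}\label{maincor}
We have $H^3(\mathbf Y_{79}\otimes\Qbar,\Q_5)\simeq\rho_{F_{79},5}$ and $L(\mathbf Y_{79},s)=L(s,F_{79},\spin)$. Likewise $L(Y_1,s)$ is the spin $L$-function of a non-lift newform in $S_3(K(431))$.
\end{cor}
\begin{proof}
For $t=-1$ and $t=1$ we have $D=-79$ and $D=-431$. A form of general type is not a Gritsenko lift, so $\FFF_{-1}$ is a multiple of $F_{79}$.
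\end{proof}

\begin{remar}
The non-rigid threefolds proved modular in \cite{DPS}, \cite{CSvS} and \cite{Du} have $H^3$ induced or reducible. By Theorem \ref{main}, this never happens for $Y_t$. Some individual examples that are not lifts, treated by the $2$-adic Faltings-Serre method, are announced in \cite[Remark 1.6]{DT}, where it is explained why that method fails for $\mathbf Y_{79}$. The mod-$3$ results of \cite{BCGP} do not reach $\mathbf Y_{79}$ either, since they exclude the Frobenius polynomial $(x^2+x+2)^2$ at $2$.
\end{remar}

\begin{remar}
As pointed out in \cite[Remark 1.5]{DT}, the representation \eqref{cong} is reducible over $\Q(\zeta_5)$, so the usual lifting theorems do not apply to it. The theorem of Allen, Newton and Thorne \cite{ANT} needs a Steinberg prime, which $\mathbf Y_{79}$ lacks. Other fibres are worse. If $v_5(D)=2$ then $Y_t$ is not ordinary at $5$. If $t=-11/16$ then $E$ is isogenous to its conjugate, and \eqref{cong} is absolutely reducible already over $\Q$. We therefore prove a lifting theorem suited to this family (Theorem \ref{lift}). The earlier ideas on which it draws are listed in \S 4. We do not use the computations of \cite{DT}.
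\end{remar}

In \S 2 we describe $H^3(Y_t)$ locally, and in \S 3 we study the image of Galois, which involves a Fermat-type equation. The lifting theorem is stated and outlined in \S 4, and proved in \S 5. The automorphic representation to which it is applied is constructed in \S 6. The proof of Theorem \ref{main} is completed in \S 7.

We write $G_K$ for the absolute Galois group of $K$, and $\epsilon$ for the cyclotomic character. Frobenius elements are geometric, and $\epsilon^{-1}$ has Hodge-Tate weight $1$ and slope $1$. A representation is \emph{strongly irreducible} if it is absolutely irreducible on every open subgroup. A \emph{soluble} extension means a tower of soluble Galois extensions.

\section{Local properties of \texorpdfstring{$H^3(Y_t)$}{the cohomology}}
Let $V_\ell$ be the semisimplification of $H^3(Y_t\otimes\Qbar,\Qbar_\ell)$, and let $V=V_5$. It is symplectic with multiplier $\epsilon^{-3}$, and has Hodge-Tate weights $0,1,2,3$. We use two results of Patrikis and Taylor \cite[Theorem 2.1, Corollary 2.3]{PT}. First, over some totally real field, $V$ is a sum of representations attached to polarisable cuspidal automorphic representations. Second, the Frobenius-semisimple Weil-Deligne representation of $V_\ell$ at $p$ is independent of $\ell$ (including $\ell=p$), and is pure of weight $3$. By purity it is determined by its class $[V]_p$ in the Grothendieck group of the Weil group. We compute this class using $\ell\neq p$. Put $\LL=[\Q_\ell(-1)]$ and $\Theta=1+\LL$.

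In every characteristic, the singular Weierstrass fibres of $E_A$ and $E_L$ over $\Gm$ have type $\mathrm I_1$, except that $E_{A,2}$ has type $\mathrm{II}$ in characteristic $5$. Hence both total spaces over $\Gm$ are smooth over $\Z$. Near $s=0$ and $s=\infty$ the curve $E_A$ is a Tate curve, as is $E_L$ near $z=0$. Near $z=\infty$, away from characteristic $2$, $E_L$ is the twist by $\sqrt z$ of a Tate curve.

Let $a_A(s)$ and $a_L(z)$ be the traces of Frobenius on $H^1$ of the fibres over $\FF_q$. The equation of $E_L$ can be written $z(y-x^2)=x^3-xy-y^2$, so it has $q^2$ solutions in $\FF_q^3$. Since $a_L(0)=1$, this gives
\begin{equation}\label{sum}
\sum_{z\in\FF_q^\times}a_L(z)=-1.
\end{equation}

Let $\AAA$ and $\LLL$ be the sheaves $R^1f_*\Q_\ell$ on $\Gm$ for the Weierstrass families $E_{A,s}$ and $E_{L,t/s}$. In characteristic $0$ the rank of $\AAA\otimes\LLL$ drops by $2$ at each of three points. Its inertia invariants vanish at $0$ and have class $\Theta$ at $\infty$. So $W:=H^1_c(\Gm\otimes\Qbar,\AAA\otimes\LLL)$ has dimension $6$, and its quotient by the invariants at $\infty$ is pure of weight $3$ and dimension $4$. By the Leray spectral sequence this quotient occurs in the weight $3$ part of $H^3_c$ of an open subset of $Y_t$. It is therefore all of $H^3(Y_t)$.

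\begin{lem}\label{local}\mbox{}
\begin{enumerate}
\item If $p\mid a$ then $[V]_p=1+\LL+\LL^2+\LL^3$.
\item If $p\mid b$ is odd then $[V]_p=\Theta\chi_t[U]$. Here $\chi_t$ is the character of $\Q_p(\sqrt t)$, and $U$ is unramified and pure of weight $2$, with Frobenius trace $-\sum_{s\in\FF_p^\times}\left(\frac sp\right)a_A(s)$.
\item If $p\nmid ab$ there is an exact sequence $0\to U\to H^3(Y_t)\to\Phi\to0$, where $U$ is unramified, with Frobenius trace
$$\alpha_p=-1-p-\sum_{s\in\FF_p^\times}a_A(s)a_L(t/s).$$
If $p\nmid D$ then $\Phi=0$. If $p\mid D$ then, up to an unramified quadratic twist, $\Phi(1)$ is the quotient of $H^1(E_{A,16t})$ by $H^1$ of its Weierstrass reduction.
\end{enumerate}
\end{lem}
\begin{proof}
For a virtual sheaf $\mathcal M$, let $H(\mathcal M)=-[R\Gamma_c(\Gm\otimes\Qbar_p,\mathcal M)]$. Let $\kappa$ be the quadratic Kummer sheaf of $t/s$. From Euler characteristics and the invariants at $0$ and $\infty$, we have
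$$H(\AAA)=2,\qquad H(\LLL)=1,\qquad H(1)=1-\LL,\qquad H(\kappa)=0.$$
Take as a model of the $s$-line the closure of $\{(s,z):sz=t\}$ in $\PP^1\times\PP^1$ over $\Z_p$.

If $p\mid a$, each closed point of the special fibre has $s=0$ or $z=0$. Over the henselisation there, one factor of $(\AAA-\Theta)(\LLL-\Theta)$ is zero in the Grothendieck group. By the trace formula for nearby cycles, $H$ of this product is zero. Hence $[W]=3\Theta-\Theta^2(1-\LL)=\Theta(2+\LL^2)$, which is (1). If $p\mid b$ is odd, each closed point has $s=\infty$ or $z=\infty$. The same argument for $(\AAA-\Theta)(\LLL-\kappa\Theta)$ gives $[V]_p=\Theta H(\AAA\kappa)$.

Now work on $\PP^1_{\Z_p}$, extending sheaves by zero. The total spaces are smooth and the sheaves $R^0f_*$, $R^2f_*$ are lisse. So $\AAA$ has no vanishing cycles on $\Gm$, and nor has $\LLL$ if $p\nmid ab$. For odd $p$, the twist of $\AAA$ by $\sqrt s$ is an extension of Kummer sheaves near $0$ and $\infty$, so it has no vanishing cycles at all. Its cohomology $U$ may thus be computed over $\FF_p$, and is pure because there are no invariants at $0$ or $\infty$. This proves (2).

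Let $p\nmid ab$, allowing $p=2$. The vanishing cycles of $\LLL$ at $0$ and $\infty$ lie in degree $1$. Its Euler characteristic is $-1$ on the generic fibre, and also on the special fibre by \eqref{sum}, so they are zero. Near $0$ and $\infty$, $\AAA\otimes\LLL$ is an extension of $\LLL(-1)$ by $\LLL$. Hence $\AAA\otimes\LLL$ can have vanishing cycles only at a point of $\Gm$ where neither factor is lisse. Such a point exists only if $p\mid D$, and is then the reduction of the section $i:s=16t$. On the strict henselisation at that point there is an exact sequence
$$0\to\Q_\ell\to\LLL\to\Q_\ell(-1)\to i_*\Q_\ell(-1)\to0.$$
Tensoring with $\AAA$, the vanishing cycles are those of $i_*i^*\AAA(-1)$, shifted to degree $1$. This is $\Phi$. On the special fibre $H^2_c$ vanishes, because of the monodromy at $0$, and the invariants at $\infty$ lie in $H^1_c$. Now (3) follows from the vanishing cycle sequence and the trace formula.
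\end{proof}

For $p=2,3$, the point of order $5$ and the Hasse bound force $a_A(s)=-2,-1$ respectively. So \eqref{sum} gives $\alpha_2=\alpha_3=-5$, in agreement with the eigenvalues of $F_{79}$.

\begin{cor}\label{cond}
The conductor of $V$ has the exponents listed in Theorem \ref{main}. If $a\ne\pm1$ then $V$ is strongly irreducible.
\end{cor}
\begin{proof}
By purity, the monodromy operator has rank $3$ in case (1), which gives the last assertion. It has rank $2$ in case (2). If $5\neq p\mid D$ then $\Phi$ is unramified of dimension $1$ and weight $4$, so the rank is $1$.

If $5\mid D$ then $16t\equiv2\pmod5$. The invariant $c_4=s^4+12s^3+14s^2-12s+1$ of $E_{A,16t}$ has valuation $1$, and its discriminant has valuation $v_5(D)\in\{2,3\}$. So the reduction is additive and potentially good, and $\Phi$ has conductor exponent $2$.
\end{proof}

\begin{lem}\label{slopes}
The slopes of $V$ at $5$ are $0,\sigma,3-\sigma,3$, with $1\le\sigma\le3/2$. If $v_5(D)\neq2$ then $\sigma=1$, so $V$ is ordinary.
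\end{lem}
\begin{proof}
By duality and weak admissibility, the first assertion follows if $0$ is a slope. Both assertions are clear if $5\mid a$. Over $\FF_5$ we have $a_A(2)=0$, and $a_A(s)\equiv1\pmod5$ for $s\neq2$. So if $5\mid b$, the trace in Lemma \ref{local}(2) is a unit, and both $0$ and $1$ are slopes.

Let $5\nmid ab$. By \eqref{sum}, $\alpha_5\equiv a_L(t/2)\pmod 5$. This is $\pm1$ for a nodal fibre, and $\pm2$ for a smooth one, because of the point of order $4$. So $0$ is a slope. If $v_5(D)=3$ then $j(E_{A,16t})$ is a $5$-adic unit. The curve is then potentially ordinary, and $\Phi$ has slopes $1,2$.

Finally let $5\nmid D$, so $V$ is crystalline. If $\sigma>1$, it has a non-ordinary $2$-dimensional crystalline subquotient with Hodge-Tate weights $1,2$. Inertia acts on the reduction of this subquotient through characters of level $2$. But $E$ is ordinary at $\sqrt5$, since $u\equiv2$ and $a_L(t/2)=\pm2$. By \eqref{cong}, the inertial characters of $\overline V$ have order dividing $4$, a contradiction.
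\end{proof}

\section{The image of Galois}
Denote conjugation in $F$ by a dash. Let $\zeta=\zeta_5$, $\pi=\sqrt5$ and $w=\frac{-1+\sqrt5}2$. Then $w$ is a fundamental unit and $u=w^5$. Write $16t=A/B$ in lowest terms, and put $\beta=Bu-A$. It is coprime to $2AB$. From $2\beta=-(11B+2A)+\pi^3B$ we see that only $\pi$ can divide both $\beta$ and $\beta'$, and that $v_\pi(\beta)=v_5(D)\in\{0,2,3\}$. Call $t$ \emph{special} if $\beta/\beta'$ is a fifth power in $F$.

With $z=t/u$, we have $j(E)=(16z^2-16z+1)^3/(z^4(1-16z))$ and $1-16z=\beta/(Bu)$. So at an odd prime $\qq$ dividing $A$, $B$ or $\beta$, the curve $E$ is a quadratic twist of a Tate curve. Its parameter is $q_E=\xi^kf(\xi)$, where $(\xi,k)$ is $(z,4)$, $(1/z,1)$ or $(1-16z,1)$ respectively, and $f\in\Z[\frac12][[\xi]]^\times$. Now $u\equiv u'\pmod{\pi^3}$, and the fifth powers in $1+\pi\OOO_{F,\pi}$ are exactly $1+\pi^3\OOO_{F,\pi}$. Therefore, modulo fifth powers in $F_\qq^\times$,
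\begin{equation}\label{tate}
q_E/q_{E'}\equiv1\ \text{ if }\qq\mid AB,\qquad q_E/q_{E'}\equiv\beta/\beta'\ \text{ if }\qq=(\pi)\text{ divides }\beta.
\end{equation}

\begin{lem}\label{nonspecial}
If $t$ is not special, some element of $G_F$ has order $5$ on $E[5]$ and acts trivially on $E'[5]$.
\end{lem}
\begin{proof}
If $5\nmid v_\qq(\beta)$ for some $\qq\neq(\pi)$, use inertia at $\qq$, where $E'$ has good reduction. Otherwise $\beta/\beta'$ is $w^i$ times a fifth power, with $5\nmid i$. As $w=-\frac12(1-\pi)$, this is not a fifth power in $F_\pi$. Hence $\pi\mid\beta$, for otherwise $\beta/\beta'\equiv1\pmod{\pi^3}$. At $\pi$, the parameters $q_E$ and $q_{E'}$ have the same valuation, $2$ or $3$. By \eqref{tate} they are independent modulo fifth powers, and Kummer theory provides the element.
\end{proof}

\begin{lem}\label{special}
Suppose that $t$ is special.
\begin{enumerate}
\item We have $v_5(D)\neq2$. If $a=\pm1$ then $t=1/176$ or $1/88$.
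\item There is an odd prime $\qq$ at which $E$ and $E'$ are twists of Tate curves, with $5\nmid v_\qq(q_E)$ and $q_E/q_{E'}$ a fifth power.
\end{enumerate}
\end{lem}
\begin{proof}
By Hilbert's Theorem 90, $\beta$ is a rational multiple of $\gamma^5$, where $\gamma=nw-m$ with $m,n$ coprime integers. Expanding, $\gamma^5=nN_2u-mN_1$, where
\begin{align*}
N_1&=m^4-3m^3n+4m^2n^2-2mn^3+n^4=\mathrm{Norm}(n+(n-m)\zeta),\\
N_2&=m^4+2m^3n+4m^2n^2+3mn^3+n^4=\mathrm{Norm}(m+(m+n)\zeta).
\end{align*}
So $16t=mN_1/(nN_2)$, and $mn\ne0$. Both $N_i$ are odd. A common prime factor of $mN_1$ and $nN_2$ divides $\gamma^5$, so is $5$. If $m\not\equiv2n\pmod5$ then $5\nmid N_1N_2$, $\beta=\pm\gamma^5$ and $v_\pi(\beta)=0$. Otherwise $5$ exactly divides each $N_i$, $\beta=\pm\gamma^5/5$ and $v_\pi(\beta)=3$.

If $a=\pm1$ then $N_1\in\{1,5\}$. Since $\mathrm{Norm}(x+y\zeta)\ge(x^2+y^2)^2/4$, this forces $\pm(m,n)=(1,1)$ or $(2,1)$, so $16t=1/11$ or $2/11$. This proves (1).

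Suppose that (2) fails. By \eqref{tate}, $v_\pi(\beta)=0$ and the odd parts of $A$ and $B$ are fifth powers. We may assume that $\beta=\gamma^5$. The $N_i$ are fifth powers prime to $5$. So $n+(n-m)\zeta$ and $m+(m+n)\zeta$, each coprime to its other conjugates, are units times fifth powers in $\Z[\zeta]$. Such a number $x+y\zeta$ is congruent mod $5$ to $\zeta^k(x+y\zeta^{-1})$ for some $k$, and comparing coefficients gives $5\mid xy(x-y)$. Thus $5$ divides $mn(n-m)$ and $mn(n+m)$. It follows that $5\mid mn$, so $5^5$ divides one of $A$ and $B$.

The equation $Bu-A=\gamma^5$ shows that the other one is a fifth power in $F_\pi$. As $2$ is not a fifth power there, it is a fifth power in $\Z$. With $\lambda=1-\zeta$, we have reached a solution in $\Z[\zeta]$ of
\begin{equation}\label{fermat}
X^5+Y^5=\eta\,2^i\lambda^{5k}Z^5,
\end{equation}
where $\eta$ is a unit, $i\geq0$, $k\ge1$, $X$ and $Y$ are coprime, and $\lambda\nmid XYZ$.

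Kummer's descent applies to \eqref{fermat}. The five numbers $(X+\zeta^jY)/\lambda$ are integral, pairwise coprime, and distinct mod $\lambda$. Exactly one is divisible by $\lambda$, so $k\ge2$, and that one is a unit times $2^{i_1}\lambda^{5(k-1)}Z_1^5$. As $2$ is prime in $\Z[\zeta]$, two of the others are units times fifth powers $X_1^5$ and $Y_1^5$. The linear relation between these three numbers reads
$$X_1^5+\eta_1Y_1^5=\eta_2\,2^{i_1}\lambda^{5(k-1)}Z_1^5,$$
with $\eta_1,\eta_2$ units. Then $\eta_1$ is congruent mod $5$ to a rational integer, so is a fifth power by Kummer's lemma. This solves \eqref{fermat} with $k-1$ in place of $k$. Taking $k$ minimal gives a contradiction.
\end{proof}

\begin{prop}\label{image}\mbox{}
\begin{enumerate}
\item The image of $G_{\Q(\zeta)}$ on $E[5]$ is $\SL_2(\FF_5)$. If $t$ is not special, its image on $E[5]\oplus E'[5]$ is $\SL_2(\FF_5)^2$, so $\overline V$ is absolutely irreducible.
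\item There are $g_1,g_2\in G_\Q\setminus G_F$ such that $g_1^2$ acts on $\overline V$ as a scalar, and $g_2^2$ has trace $0$ on $E[5]$.
\item $V$ is strongly irreducible.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The curve $X_0(20):y^2=(x+1)(x^2+4)$ and its twist by $5$, of conductor $100$, have rank $0$ \cite{Cr}. So $X_0(20)(F)$ embeds in $X_0(20)(\FF_9)\simeq\Z/2\times\Z/6$. It does not contain the full $2$-torsion, so it consists of the six cusps. As $E$ has a point of order $4$, $E[5]$ is irreducible. The image has order divisible by $5$, by Lemmas \ref{nonspecial} and \ref{special}(2), so contains $\SL_2(\FF_5)$. The second assertion follows from Lemma \ref{nonspecial} and Goursat's lemma.

(2) Any $g\notin G_F$ maps $E[5]$ to $E'[5]$, commuting with $g^2$. So if $g^2$ is a scalar on $E[5]$, it is a scalar on $\overline V$. Suppose that the joint image is $\SL_2(\FF_5)^2$. As $h$ runs through $G_{\Q(\zeta)}$, the element $(hg)^2=h(ghg^{-1})g^2$ gives every matrix of determinant $-1$ on $E[5]$, and we are done.

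Otherwise Goursat's lemma gives a linear isomorphism $\phi:E[5]\to E'[5]$ commuting up to scalars with $G_{\Q(\zeta)}$. It does so with $G_F$ too, since $\mathrm{PSL}_2(\FF_5)$ has trivial centraliser in $\PGL_2(\FF_5)\simeq S_5$. For the same reason, sending $g\notin G_F$ to $\phi^{-1}g$ extends the projective representation on $E[5]$ to a homomorphism $G_\Q\to S_5$. Here $t$ is special. By Lemma \ref{special}(2), some element of $G_F$ acts on $E[5]$ and $E'[5]$ by the same non-trivial unipotent matrix in symplectic bases. Hence $\phi$ multiplies the Weil pairing by a square, whereas $g$ multiplies it by the non-square $\epsilon(g)$. So $G_\Q\setminus G_F$ maps onto the odd permutations. Take $g_1$ above a transposition and $g_2$ above a $4$-cycle.

(3) Suppose not. Since its Hodge-Tate weights are distinct, $V$ is reducible or induced. Now $\SL_2(\FF_5)$ has no proper subgroup of index at most $4$. So either $V$ is a sum of two $2$-dimensional representations, in which case we put $F_1=\Q$, or it is induced from a quadratic field $F_1$. The slope $0$ occurs only once, so $5$ splits in $F_1$. In both cases $E[5]\simeq E'[5]$ over $FF_1$, so $t$ is special by (1). By Corollary \ref{cond} and Lemma \ref{special}(1), $t=1/176$ or $1/88$.

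For these values, $V$ is unramified outside $2,5,11$. Suppose that $F_1$ is quadratic. It is unramified at $11$ by Lemma \ref{local}(2), and $3$ splits in it because $\alpha_3\neq0$. But in none of $\Q(\sqrt{-1})$, $\Q(\sqrt{\pm2})$ do both $3$ and $5$ split. So $F_1=\Q$. At a prime above $11$, $E$ and $E'$ are twists of Tate curves by $\sqrt{t/u}$ and $\sqrt{t/u'}$. Since $\mu_5\subset\Q_{11}$ and $uu'=-1$ is not a square in $\Q_{11}$, this contradicts $E[5]\simeq E'[5]$.
\end{proof}

\section{A lifting theorem, and an outline of its proof}
In this section and the next, $p\ge5$ is prime and $K$ is an imaginary CM field, with maximal real subfield $K^+$. Fix $\Qbar_p\simeq\mathbb C$. Let $\GGG$ be the group $\GGG_4$ of \cite[\S 2.1]{CHT}. A continuous, finitely ramified $\rho:G_K\to\GL_4(\Qbar_p)$ is \emph{polarised} if it extends to $r:G_{K^+}\to\GGG(\Qbar_p)$ with multiplier $\epsilon^{-3}$. It is \emph{automorphic} if it is the representation $\rho_\Pi$ attached to a regular algebraic, conjugate self-dual, cuspidal $\Pi$ on $\GL_4/K$. Each $\rho_\Pi$ is polarised and satisfies local-global compatibility, and automorphy of a strongly irreducible representation is unaffected by soluble CM base change and descent \cite[Theorem 2.1.1, Lemma 2.2.2]{BLGGT}, \cite{Ca}. \emph{Ordinary} means ordinary of some dominant algebraic weight at every place above $p$ \cite[Definition 2.5]{T2}.

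A \emph{$p'$-element} of a profinite group is one generating a closed subgroup of order prime to $p$. We call $\rho$ \emph{spanning} if the images of the $p'$-elements of $G_{K(\zeta_p)}$ span $M_4(\Qbar_p)$. This is one of the conditions of adequacy \cite[Appendix]{T1}, but imposed in characteristic $0$.

\begin{thm}\label{lift}
Let $\rho$ be polarised and $\rho_\Pi$ automorphic, both spanning, with the same semisimplified reduction $\rhobar$. Suppose that some $g_0\in G_K$ has $\rhobar(g_0)$ scalar and $\epsilon(g_0)\not\equiv1\pmod p$. Suppose also that one of the following holds.
\begin{itemize}
\item[(O)] Both representations are ordinary.
\item[(N)] $\rhobar$ is absolutely irreducible. At each $v\mid p$, both representations are de Rham with Hodge-Tate weights $0,1,2,3$ at every embedding, and each has slopes of the form $0,\sigma,3-\sigma,3$ with $1<\sigma<2$.
\end{itemize}
Then $\rho$ is automorphic.
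\end{thm}

Taylor-Wiles places may fail to kill the dual Selmer group of $\rhobar$. The patched deformation space can then have several components even when the local conditions are irreducible. For \eqref{cong}, the representations induced from $F$ form a locus of full dimension. Our aim is to join $\rho$ to $\rho_\Pi$ while avoiding the closed point.

We glue the two representations along $\rhobar$, and deform the result in a new variable $T$, keeping it constant at the bad places. To any finite order this is an embedding problem, which can be solved, with large image, after soluble base change. Because the image is large, Taylor-Wiles places reduce the obstruction group of the approximate family to one killed by a power of the maximal ideal that is known in advance. Newton's method then gives an exact family in the patched space. It has two branches, through $\rho$ and $\rho_\Pi$, which meet at an unobstructed point with values in $k[[T]]$. At that point we run Taylor's Ihara avoidance argument \cite{Ta}.

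The use of one-dimensional primes of characteristic $p$ is due to Skinner and Wiles \cite{SW}, and in higher rank to Thorne \cite{T2}. Dotto and Thorne \cite{DoT} use such primes inside a patched space, for $\GL_2$. They also patch the Galois groups, and they credit Pan with the idea of working over the closed point of the local rings. Our Newton step is the relative lifting method of Fakhruddin, Khare and Patrikis \cite{FKP}. The principle that large image in characteristic $0$ can replace residual hypotheses appears in \cite{Pa} and \cite{NT}; see also \cite{T4} for related work on $\GL_2$.

\section{Proof of Theorem \ref{lift}}
\subsection{Preliminary reductions}\label{reductions}
Let $\OOO$ be the ring of integers of a large enough $p$-adic field, with uniformiser $\varpi$ and residue field $k$. The extensions $r$ and $r_\Pi$ can be taken to have values in $\GGG(\OOO)$ \cite[Lemma 2.1.5]{CHT}, so each is given by a lattice with a perfect symmetric pairing. Choose a maximal isotropic flag of $G_K$-submodules in the reduction, and a cocharacter of the orthogonal group over $\OOO$ splitting it. Conjugating by its value at a high root of $\varpi$ makes the reduction semisimple. Two such pairings on $\rhobar$ differ by a self-adjoint automorphism. After enlarging $k$, a polynomial in this automorphism is a square root of it, so the pairings are equivalent. Thus we may assume that $r$ and $r_\Pi$ have the same reduction $\bar r$.

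There are soluble totally real extensions with prescribed completions at finitely many places, and disjoint from a given finite extension \cite[Lemma 4.1.2]{CHT}. Compact $p$-adic analytic groups have open Frattini subgroups, so we can, and always do, choose them to preserve the joint image of $\epsilon$ and the representations under consideration. We may therefore assume that $K/K^+$ is unramified at all finite places, that $[K^+:\Q]$ is even, and that there is a finite set $S=S_p\sqcup\Sigma\sqcup S_a$ of places of $K^+$, split in $K$, as follows. (We identify each split place with a chosen place of $K$ above it.)
\begin{itemize}
\item Both representations are unramified outside $S_p\cup\Sigma$ and unipotently ramified on $\Sigma$. At places in $S_p\cup\Sigma$, both $\rhobar$ and $\epsilon\bmod p$ are trivial.
\item $S_p$ is the set of $v\mid p$, and $[K_v:\Q_p]>7$ for these. In case (O), the inertial characters on the two flags are trivial on the torsion of $\OOO_{K_v}^\times$. In case (N) both representations are crystalline. (No two slopes differ by $1$, so there is no monodromy.)
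\item $S_a$ is non-empty. It consists of absolutely unramified places of residue characteristic greater than $5$, whose Frobenius acts like $g_0$ on $\rhobar$ and $\mu_p$.
\end{itemize}
These conditions persist in extensions where $S$ splits completely.

Let $r_A$ be a lift of $\bar r$ to an Artinian ring $A$, always with multiplier $\epsilon^{-3}$. For a finite $A$-module $X$, put $\ad_X=M_4(A)\otimes_AX$ and $\ad_X^*=\Hom(\ad_X,\mu_{p^\infty})$. For $p^NA=0$, let $K_N/K$ be the field cut out by $\ad_A$ and $\mu_{p^N}$. The prime-to-$p$ part of $g_0$ has scalar image under $r_A$. So it is central in $\mathrm{Gal}(K_N/K^+)$, and acts on $\ad^*_X$ by a scalar not congruent to $1$. Hence
\begin{equation}\label{sah}
H^i(\mathrm{Gal}(K_N/K^+),\ad_X^*)=0\quad\text{for all }i\geq0.
\end{equation}

\subsection{Deformation rings and automorphic forms}\label{standard}
This subsection collects the standard results that we need. In case (N) let $\Lambda=\OOO$. In case (O) let $\Lambda$ be the completed group algebra of $\prod_{v\in S_p}(\OOO_{K_v}^\times/\text{torsion})^4$, with universal inertial characters $\psi_{v,1},\ldots,\psi_{v,4}$. Let $B$ be the completed tensor product of $\Lambda$ and the unrestricted local lifting rings at $v\in S$. Define quotients $B^\bullet$, for $\bullet\in\{1,\chi\}$, by the following conditions.

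At $v\in\Sigma$, the characteristic polynomial on inertia is $(X-1)^4$ if $\bullet=1$. If $\bullet=\chi$ it is $\prod_i(X-\chi_{v,i})$, for four distinct characters $\chi_{v,i}$ of order dividing $p$. At $v\in S_a$ there is no condition; all lifts are unramified there. At $v\in S_p$, in case (O), we take the closure of the characteristic $0$ lifts having a stable flag with inertial characters $\psi_{v,i}$. This is geometrically irreducible \cite[Proposition 3.14]{T2}.

In case (N), consider the crystalline lifts at $v\in S_p$ with the given weights and shape of slopes. By weak admissibility, each has a filtration whose graded pieces are an unramified character, a Tate twist of a $2$-dimensional non-ordinary Barsotti-Tate representation, and an unramified twist of $\epsilon^{-3}$. It lies on the same component of the crystalline lifting ring as the sum of these pieces \cite[\S 1.4]{BLGGT}. All $2$-dimensional non-ordinary Barsotti-Tate lifts of the trivial representation lie on one component \cite[Corollary 2.5.16]{Ki}, \cite[Proposition 2.3]{Gee}. So all our lifts lie on one geometric component, which we take as the local condition.

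By \cite[Proposition 3.1]{Ta} and the usual dimension formulas, we have the following.
\begin{itemize}
\item[(L)] Both $B^\bullet$ are equidimensional of dimension $d=\dim\Lambda+16|S|+6[K^+:\Q]$, with generic points of characteristic $0$. The scheme $\Spec B^\chi$ is irreducible, $B^1/\varpi=B^\chi/\varpi$, and each minimal prime of $B^1/\varpi$ contains a unique minimal prime of $B^1$.
\end{itemize}

A \emph{Taylor-Wiles set of level $N$} is a finite set $Q$ of places $v\notin S$, split in $K(\mu_{p^N})$, with $\rhobar(\Frob_v)$ semisimple and non-scalar, together with a chosen eigenvalue of each $\rhobar(\Frob_v)$. For a lift of $\bar r$, let $e_v$ be the corresponding spectral idempotent of a lift of $\Frob_v$. The lift has \emph{type $Q$} if it is unramified outside $S\cup Q$ and, for $v\in Q$, a generator of tame inertia acts as
\begin{equation}\label{tw}
1+(y_v-1)e_v
\end{equation}
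for a scalar $y_v$. Note that $y_v$ is determined by the trace. Let $R_Q$ be the $B$-algebra classifying deformations of type $Q$ that are framed at $S$. It exists even if $\rhobar$ is reducible, as $S\neq\emptyset$. Put $h=|Q|-6[K^+:\Q]$.

For $r_A$ of type $Q$, with $p^NA=0$, let $H_Q(X)$ be the Pontryagin dual of
$$\{\psi\in H^1(K^+,\ad_X^*)\text{ unramified outside }S:\ \psi(\Frob_v)(e_v\otimes X)=0\text{ for }v\in Q\}.$$
The Poitou-Tate sequence and Euler characteristic formulas give the following, as in \cite[\S\S 2.2, 2.3]{CHT} and \cite[\S 4]{T1}, where $X=k$.
\begin{itemize}
\item[(D1)] $\length\Der_B(R_Q,X)=h\length X+\length H_Q(X)$. The ring $R_\emptyset$ has a presentation over $B$ with $g$ generators and $g+6[K^+:\Q]$ relations, for some $g$.
\item[(D2)] Consider lifting a point of $R_Q$ along a square-zero extension of $B$-algebras with kernel $X$. If the lift exists locally at $Q$, the obstruction lies in $H_Q(X)$. It is functorial in the extension.
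\end{itemize}
The conditions defining the dual of $H_Q(X)$ can be tested after any inclusion $\ad_X^*\subset\ad_{X_1}^*$, and $H^0(K^+,\ad_X^*)=0$ by \eqref{sah}. So $H_Q$ is right exact, that is,
\begin{equation}\label{exact}
H_Q(X)=H_Q(A)\otimes_AX.
\end{equation}

Now take the definite unitary group in four variables over $K^+$ that is quasi-split at all finite places. We use Iwahori level with character $\bullet$ at $\Sigma$, principal congruence level at $S_a$, and the parahoric levels and projectors of \cite[\S 5]{T1}, \cite[\S 7]{T3} at $Q$. In case (O) we take the module of Hida families over $\Lambda$ \cite{Ger}. In case (N) we take trivial weight and hyperspecial level at $p$. We then take the summand on which, for all $v\in S_p$, the spherical operators $T_{v,1},T_{v,3}$ are invertible and $T_{v,2}$ is topologically nilpotent. This is exactly the condition on slopes in (N). Localising at $\rhobar$ gives modules $M_Q^\bullet$. The $\Lambda$-algebra $\TT_Q^\bullet$ generated by the unramified Hecke operators carries a $4$-dimensional determinant of $G_K$, in the sense of \cite{Ch}. Let $\Delta_Q$ be the $p$-part of $\prod_{v\in Q}k(v)^\times$. The following are in \cite[\S\S 5, 6, 8]{T1} and \cite[\S 4]{T2}.
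\begin{itemize}
\item[(A1)] $M_Q^\bullet$ is finite free over $\Lambda[\Delta_Q]$, with coinvariants $M_\emptyset^\bullet$, and $M_Q^1/\varpi=M_Q^\chi/\varpi$. These identifications respect Hecke operators.
\item[(A2)] $\TT_Q^\bullet$ embeds in the product of its classical points. Their Galois representations are conjugate self-dual and satisfy the local conditions above, with the $y_v$ given by generators of $\Delta_Q$.
\item[(A3)] An irreducible $\Qbar_p$-point of $R_\emptyset\otimes_BB^1$, assumed ordinary in case (O), is automorphic if and only if its determinant comes from $\TT_\emptyset^1$.
\end{itemize}
The results used at $Q$, namely \cite[Propositions 5.9, 5.12]{T1}, are local, and apply provided that the local components are generic. This holds even for reducible $\rhobar$. Indeed a non-cuspidal discrete constituent of the base change would give $\rhobar$ two constituents differing by $\epsilon$, which $g_0$ rules out.

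\subsection{Patching}\label{patching}
Suppose given Taylor-Wiles sets $Q_N$ of level $N$ and fixed size, for all large $N$. Let $\Gamma_N$ be the Galois group over $K^+$ of the maximal pro-$p$ extension, unramified outside $S\cup Q_N$, of the field cut out by $\bar r$. These groups have a bounded number of generators.

Take limits along a non-principal ultrafilter. For rings this means $\varprojlim_j$ of the ultraproducts of the quotients by the $j^{\mathrm{th}}$ power of the maximal ideal, and similarly for groups and modules. We obtain a finitely generated profinite group $\Gamma_\infty$, a $B$-algebra $R_\infty$, and modules $M_\infty^\bullet$ that are finite free over $\Lambda[[y_v-1]]$. The ring $R_\infty$ is a quotient of the unrestricted $S$-framed deformation ring $R^{\mathrm{un}}$ of $\Gamma_\infty$ over $\Lambda$. Let $P$ be the universal ring over $\Lambda$ for determinants lifting that of $\rhobar$, on the index $2$ subgroup of $\Gamma_\infty$ corresponding to $K$. It maps to $R^{\mathrm{un}}$, and acts on $M_\infty^\bullet$ through a quotient $\TT^\bullet_\infty$. Let $Z^\bullet\subset\Spec R^{\mathrm{un}}$ be the preimage of $\Spec\TT_\infty^\bullet$. By (A1), $Z^1$ and $Z^\chi$ have the same points of characteristic $p$.

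\begin{lem}\label{support}
Any irreducible component of $Z^\bullet$ containing an absolutely irreducible representation has dimension $d+h$, and lies in $\Spec R_\infty\otimes_BB^\bullet$.
\end{lem}
\begin{proof}
The ring $\TT=\TT_\infty^\bullet$ is finite and torsion-free over $\Lambda[[y_v-1]]$. So its components have dimension $\dim\Lambda+|Q_N|$ and dominate $\Spec\Lambda$. The Cayley-Hamilton algebra of its determinant is finite over $\TT$ \cite[Proposition 3.6]{WE}, and is Azumaya over the absolutely irreducible locus \cite[Corollary 2.23]{Ch}.

Consider the finite type $\TT$-scheme classifying $4$-dimensional matrix representations of this algebra with the given determinant, together with a symmetric polarising pairing. Over the irreducible locus it is open and closed in a $\Gm$-torsor over a $\PGL_4$-torsor, so it is smooth of relative dimension $16$. We obtain $Z^\bullet$ by completing this scheme at $\bar r$ and adding $16(|S|-1)$ framing variables. By the dimension formula for excellent rings, our component has dimension $\dim\Lambda+|Q_N|+16|S|=d+h$. It also dominates $\Spec\Lambda$.

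It remains to check the local conditions at its generic point. Those at $\Sigma$ involve only characteristic polynomials. Condition \eqref{tw} says that a certain element $x$ of the group algebra over $P$ acts as zero. By (A2), $\tr(xg)=0$ in $\TT$ for all $g$, so $x$ acts as zero at an absolutely irreducible point.

In case (O), the same argument shows that $\prod_{i=1}^4(g_i-\psi_{v,i}(g_i))$ acts as zero for all $g_i$ in inertia at $v\in S_p$. Also, inertia has characteristic polynomial $\prod_i(X-\psi_{v,i})$. The $\psi_{v,i}$ are distinct at the generic point, so there is a flag with these inertial characters \cite[Lemma 6.2.11]{ACC}. Being unique, it is stable under the decomposition group.

In case (N), $\rhobar$ is absolutely irreducible, so the determinant over $\TT^\bullet_{Q_N}$ comes from a representation, unique up to conjugacy. By (A2) it satisfies the condition at $p$, and this passes to the limit.
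\end{proof}

\subsection{An approximate family}
The pair $(r,r_\Pi)$ is a lift $r_0$ of $\bar r$ to $A_0=\OOO\times_k\OOO$. Its local restrictions and weights give a map $B\to B^1\to A_0$. Let $C=A_0[[T]]$, with maximal ideal $\mm$, and let $I_j=T\mm^j$. We regard $C$ as a $B$-algebra through $A_0$.

For a lift to any ring $A$, let $\EEE\subset M_4(A)$ be the $A$-span of the images of the $p'$-elements of $G_{K(\zeta_p)}$. Some of these images are non-scalar, so $\EEE$ is also spanned by their spectral idempotents $e\neq0,1$. As $\rho$ and $\rho_\Pi$ are spanning, there is an $m$ with $p^mM_4(A_0)\subset\EEE$ for $r_0$. Fix $c\geq1$ such that
$$\mm^c\subset(T^2,p^{2m}).$$
Neither $m$ nor $c$ is affected by our base changes.

\begin{lem}\label{approx}
After a soluble base change in which $S$ splits completely, $r_0$ lifts to a $B$-algebra map $R_\emptyset\to C/I_{2c}$ for which $\EEE\supset\mm^cM_4$.
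\end{lem}
\begin{proof}
By induction on $j$, we construct a lift to $C/I_j$ such that the image of $G_K$ contains $1+TM_4$. For $j=0$ take $r_0$. Given the lift to $C/I_j$, let $X=I_j/I_{j+1}$.

By \eqref{sah} and the Chebotarev density theorem, a class in $H^1(K^+,\ad_X^*)$ that is locally trivial at almost all places is zero. By Poitou-Tate duality, a class in $H^2(K^+,\ad_X)$ that is locally trivial everywhere is zero, and $H^1(K^+,\ad_X)$ surjects onto any finite product of local $H^1$'s.

The obstruction to lifting to $C/I_{j+1}$, with arbitrary ramification, is locally trivial. At $S$ we have the constant lifts, at other finite places the representation is unramified, and $p$ is odd. So a lift exists. We modify it by a cocycle with prescribed local classes. At $S$ we make it strictly conjugate to the constant lifts, compatibly with the given frames. At finitely many new places, split in the field cut out by $\bar r$ and $\mu_p$, we make it ramify so that the images of inertia together generate $1+M_4(X)$. The new lift is ramified at finitely many places outside $S$, with finite inertial images. A soluble base change, split at $S$ and preserving the image, removes this ramification. This completes the induction.

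Now take $j=2c$. The module $\EEE$ is stable under conjugation by $1+TM_4$. Choose an idempotent $e\neq0,1$ in $\EEE$, and let $x\in eM_4(1-e)$ and $y\in(1-e)M_4e$. We have
$$(1+Tx)e(1-Tx)=e-Tx,$$
so $Tx\in\EEE$, and similarly $Ty\in\EEE$. Next,
$$(1+Ty)Tx(1-Ty)=Tx+T^2[y,x]-T^3yxy,$$
so $T^2[y,x]\in\EEE$. The matrices $x$, $y$, $[y,x]$ and $1$ span $M_4$, so $T^2M_4\subset\EEE$. Finally $p^mM_4\subset\EEE+TM_4$, so $p^{2m}M_4\subset\EEE+T^2M_4=\EEE$.
\end{proof}

\subsection{An exact family}
Replace $K$ by the field of Lemma \ref{approx}. Let $A=C/\mm^{c+1}$, and let $r_A$ be the reduction of the lift just constructed.

\begin{lem}\label{places}
For all large $N$ there is a Taylor-Wiles set $Q_N$ of level $N$, and of size independent of $N$, with $\mm^cH_{Q_N}(A)=0$.
\end{lem}
\begin{proof}
Only finitely many classes $\psi\in H^1(K^+,\ad_A^*)$ are unramified outside $S$. It suffices to find, for each one with $\mm^c\psi\ne0$, infinitely many places $v$ that exclude it.

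By \eqref{sah}, restriction to $G_{K_N}$ is injective. So there is $\tau\in G_{K_N}$ such that $\psi(\tau)$ is non-zero on $\mm^cM_4(A)\subset\EEE$. It is then non-zero on $Ae$, for some spectral idempotent $e\ne0,1$ of a $p'$-element $g\in G_{K(\zeta_p)}$. Both $g$ and $\tau g$ fix $\mu_{p^N}$. Their images under $r_A$ differ by a scalar, so $e$ is a spectral idempotent of both. Since $\psi(\tau g)=\psi(\tau)+\psi(g)$, one of $\psi(g)$, $\psi(\tau g)$ is non-zero on $Ae$. Now apply the Chebotarev density theorem.
\end{proof}

We patch using these sets, as in \S\ref{patching}.

\begin{prop}\label{family}
There is a $B$-algebra map $R_\infty\to C$ which gives $r_0$ modulo $T$ and $r_A$ modulo $\mm^{c+1}$. For Artinian quotients $X$ of $C$, the difference $\length\Der_B(R_\infty,X)-h\length X$ is bounded.
\end{prop}
\begin{proof}
We show that for every $j\geq2c$, and all $N$ large in terms of $j$, there is a map $R_{Q_N}\to C/I_j$ with these two reductions. Lemma \ref{approx} gives the case $j=2c$.

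Suppose given such a map for $j$. Put $X=I_{j-c}/I_{j+1}$. This is an $A$-module, and is a square-zero ideal of $C/I_{j+1}$ because $j\ge2c$. Also $\mm^cX=I_j/I_{j+1}$. For large $N$ there is no local obstruction at $Q_N$, since any lift of $y_v$ lies in the finite $p$-group $1+I_0/I_{j+1}$. So by (D2), the obstruction to lifting to $C/I_{j+1}$ lies in $H_{Q_N}(\mm^cX)$.

Its image in $H_{Q_N}(X)$ is the obstruction to lifting the reduction modulo $I_{j-c}$ to $C/I_{j+1}$. By \eqref{exact}, this image lies in $\mm^cH_{Q_N}(A)\otimes X=0$. Hence there is a map to $C/I_{j+1}$ agreeing with the given one modulo $I_{j-c}$. As $I_{j-c}\subset(T)\cap\mm^{c+1}$, the induction is complete. Letting $j$ grow slowly with $N$ and passing to the limit gives $R_\infty\to C$.

Let $A_1$ be an Artinian quotient of $C$ surjecting onto $A$ and $X$. For $N$ in a set belonging to the ultrafilter, our map to $A_1$ comes from $R_{Q_N}$, and $\Der_B(R_\infty,X)=\Der_B(R_{Q_N},X)$. By \eqref{exact}, $H_{Q_N}(A_1)/\mm^{c+1}=H_{Q_N}(A)$ is killed by $\mm^c$. By Nakayama's lemma, $H_{Q_N}(A_1)=H_{Q_N}(A)$. So $H_{Q_N}(X)$ is a quotient of the fixed finite group $H_\emptyset(A)$, and (D1) gives the bound.
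\end{proof}

\subsection{Completion of the proof}
The two maps $C\to\OOO[[T]]$ define irreducible closed subsets $\mathcal C$ and $\mathcal C_\Pi$ of $\Spec R_\infty\otimes_BB^1$. They contain the points $x$ and $x_\Pi$ given by $r$ and $r_\Pi$. Both contain the point $y$ defined by $C\to k[[T]]$, which lies over the closed point of $\Spec B$. At $y$ we have $T^cM_4\subset\EEE+T^{c+1}M_4$, so by Nakayama's lemma the representation there is absolutely irreducible.

We first show that $y\in Z^1$. By (A3), $x_\Pi$ lies on a component of $Z^1$, which has dimension $d+h$ by Lemma \ref{support}. Its fibre over $\Spec B^1$ therefore has dimension at least $h$ at $x_\Pi$. By Proposition \ref{family} with $X=\OOO/\varpi^j$, the corresponding fibre of $\Spec R_\infty$ has embedding dimension $h$ at $x_\Pi$. So that fibre is regular at $x_\Pi$, and is contained in $Z^1$ near $x_\Pi$. It contains the generic point of $\mathcal C_\Pi$, because $B\to\OOO[[T]]$ has constant values. Thus $\mathcal C_\Pi\subset Z^1$, and $y\in Z^1$.

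Next we describe a neighbourhood of $y$. Write $R_\infty$ as a quotient of $B[[x_1,\ldots,x_g]]$. By Proposition \ref{family} with $X=k[T]/T^j$, the kernel contains elements $f_1,\ldots,f_{g-h}$ whose Jacobian matrix has rank $g-h$ at $y$. Let $R'$ be the quotient by these elements. Then $B\to R'_y$ is flat with geometrically regular closed fibre, so it is a regular homomorphism, by Andr\'e's theorem.

Let $\qq$ be a prime of $B$, and $\widetilde B$ the normalisation of $B/\qq$, which is local and finite over $B$. Then $R'_y\otimes_B\widetilde B$ is normal. It is local, because $k$ is algebraically closed in $k((T))$. So it is a domain, and so is its subring $R'_y/\qq$. Hence $\Spec R'/\qq$ has a unique component $X(\qq)$ through $y$. It dominates $\Spec B/\qq$ and has dimension $\dim B/\qq+h$. By Lemma \ref{support}, every component of $Z^\bullet$ through $y$ is $X(\qq)$ for a minimal prime $\qq$ of $B^\bullet$.

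Since $y$ has characteristic $p$, it lies in $Z^\chi$. So $Z^\chi\supset X(\qq^\chi)$, where $\qq^\chi$ is the unique minimal prime of $B^\chi$. Choose a minimal prime $\qq$ of $B^1$ with $\mathcal C\subset X(\qq)$, and a prime $\bar\qq$ minimal over $(\qq,\varpi)$. Then $X(\bar\qq)\subset X(\qq^\chi)$ has characteristic $p$, so it lies in $Z^1$. A component of $Z^1$ containing it is $X(\qq_1)$, for a minimal prime $\qq_1\subset\bar\qq$ of $B^1$. By (L), $\qq_1=\qq$. Therefore $x\in\mathcal C\subset Z^1$.

So the determinant of $\rho$ is in the support of $M_\infty^1$. All the $y_v$ equal $1$ at this point, so it is in the support of $M_\infty^1/(y_v-1)=M_\emptyset^1$. By (A3) and soluble descent, $\rho$ is automorphic. \qed

\section{A congruent automorphic representation with large image}
From now on $p=5$. Say that we are in case (O) if $V$ is ordinary, and in case (N) otherwise. Automorphic induction from $F$ will give lifts of $\overline V$, but these are not spanning. To leave the induced locus we use types that are congruent to the trivial one, a device familiar from \cite{Ta} and \cite{NT2}.

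\begin{prop}\label{seed}
There are a soluble CM extension $K/\Q$, linearly disjoint from the field cut out by $\overline V$ and $\mu_5$, and an automorphic $\rho_\Pi$ over $K$ with reduction $\overline V|_{G_K}$, with the following properties. At some place prime to $5$, $\Pi$ is a twist of the Steinberg representation. Above $5$, $\rho_\Pi$ satisfies the same one of the local conditions in \textup{(O)} and \textup{(N)} as $V$.
\end{prop}
\begin{proof}
All base changes below are chosen to be disjoint from that field. Using $g_2$ from Proposition \ref{image}, choose a prime $q\nmid10abD$, inert in $F$, whose Frobenius in $G_F$ has trace $0$ on $E[5]$. Then $q$ has order $4$ mod $5$. Fix a character $\theta$ of $\FF_{q^4}^\times$ of order $5$. It is trivial on $\FF_{q^2}^\times$, and has four distinct conjugates.

Let $E_1$ be the twist of $E$ by $\Q(\zeta)/F$, so that $H^1(E_1,\FF_5)(-1)\simeq H^1(E,\FF_5)$. At $q$, $E_1[5]\simeq\Z/5\oplus\mu_5$ is the $5$-torsion of a Tate curve. At $\pi$, $E_1$ is potentially ordinary or potentially multiplicative, as we saw in \S\S 2 and 3. The twist of $X(5)$ by $E_1[5]$ is $\PP^1_F$. By weak approximation there is a curve $E_2/F$ with $E_2[5]\simeq E_1[5]$, split multiplicative at $q$, and potentially ordinary or potentially multiplicative at $\pi$. It is modular, by \cite{FLS}.

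Choose a soluble totally real field $L$ of even degree, in which $q$ splits completely, and whose $5$-adic completions contain $\sqrt5$ and make $E_2$ semistable. Each $v\mid5$ of $L$ splits in $LF$, say as $v_1v_2$. Transfer the form of $E_2/LF$ to the definite quaternion algebra over $LF$ ramified at exactly the finite places above $q$. We use trivial central character, pro-$5$ Iwahori level above $5$, and enough auxiliary level for the spaces of forms to be exact in the coefficients. We make three changes to the coefficients.
\begin{itemize}
\item Above $q$, replace the trivial character of the units of the maximal order by $\theta$.
\item At the embeddings belonging to each $v_1$, replace the trivial weight by $\Sym^2\otimes\det^{-1}$, and keep the ordinary part at $v_1$.
\item At each $v_2$, in case (O), keep the ordinary part. In case (N), replace the trivial character of the pro-$5$ Iwahori subgroup by an affine generic character. This has order $5$, and occurs only in supercuspidal representations.
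\end{itemize}
The new characters are trivial mod $\varpi$, and by Hida's lemma the ordinary part mod $\varpi$ does not depend on the weight at $v_1$. So the residual eigensystem of $E_2$ lifts to the new space.

This gives a cuspidal Hilbert eigenform over $LF$. Its Galois representation, normalised to have determinant $\epsilon^{-3}$, reduces to $H^1(E,\FF_5)$. At $v_1$ it has Hodge-Tate weights $0,3$ and slopes $0,3$. At $v_2$ it has weights $1,2$, and slopes $1,2$ in case (O) or $3/2,3/2$ in case (N).

Its automorphic induction to $\GL_4/L$ \cite{AC} is self-dual and regular algebraic, and has reduction $\overline V$ by \eqref{cong}. Above $q$ it is supercuspidal, of depth zero and type $\theta$. Base change it to a soluble CM extension $K$ of $L$ in which $q$ splits completely, and which contains an imaginary quadratic field in which $5$ splits. We choose $K$ so that above $5$ the result is Iwahori-spherical in case (O), and unramified in case (N).

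The number of places of $K^+$ above $q$ is even. So there is a definite unitary group over $K^+$ which at each of them is the unit group of a division algebra of degree $4$, and which is quasi-split at all other finite places. Our representation descends to it \cite[\S 3.3 and the proof of Theorem 4.4.2]{CHT}. Above $q$, the descent contains the character $\theta$ of the units of the maximal order. Replace $\theta$ by the trivial character and lift the residual eigensystem again, including in it the Hecke operators above $5$. Whether these act by units is unchanged, so the local condition above $5$ is preserved.

The new form is an unramified character above $q$. By \cite[Proposition 3.3.2]{CHT}, its base change to $\GL_4/K$ is discrete, and is a twist of Steinberg above $q$ if it is cuspidal. If it were not cuspidal, $\overline V|_{G_K}$ would have two constituents differing by $\epsilon$. This is impossible, since $g_1^2$ is a scalar on $\overline V$ and $\epsilon(g_1^2)\equiv-1$.
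\end{proof}

The representation $\rho_\Pi$ is semisimple and its image contains a regular unipotent element, so it is strongly irreducible.

\section{Proof of Theorem \ref{main}}
Take $K$ and $\Pi$ from Proposition \ref{seed}, and let $\rho=V|_{G_K}$, which is polarised. For $g_0$ take an element of $G_K$ acting on $\overline V$ and $\mu_5$ like $g_1^2$. We first show that $\rho$ is automorphic.

\subsection{Non-special fibres}
Here $\rhobar$ is absolutely irreducible. By Lemma \ref{slopes} and Theorem \ref{lift}, we need only check that $\rho$ and $\rho_\Pi$ are spanning.

For either one, let $H$ be the derived group of the identity component of the Zariski closure of the image. It acts irreducibly, and is symplectic or contains a regular unipotent element. So $H$ is $\Sym^3\SL_2$, $\Sp_4$ or $\SL_4$. In each case its normaliser is $\Gm H$, and its four weights are distinct.

By Proposition \ref{image}(1), some $5'$-element of $G_{K(\zeta)}$ acts on $E[5]$ and $E'[5]$ with orders $3$ and $4$. Its image has four distinct eigenvalues, and lies in a maximal torus of $\Gm H$. Its powers therefore span the zero weight space of $M_4$. Every irreducible $H$-constituent of $M_4$ has $0$ as a weight. The span of the $5'$-elements is $H$-stable, so it is all of $M_4$.

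\subsection{Special fibres}
Here $V$ is ordinary, by Lemmas \ref{slopes} and \ref{special}(1). It need not be spanning, but we shall see that its neighbours in an ordinary family are. Enlarge $K$ so that the assumptions of \S\ref{reductions} hold. Neither those reductions nor \S\ref{standard} used the spanning hypothesis.

\begin{lem}\label{generic}
Let $\mathbb I\supset\Lambda$ be a domain carrying a determinant of $G_K$, with characteristic polynomial $\prod_i(X-\psi_{v,i})$ on inertia at $v\in S_p$. Suppose that it specialises to that of $\rho$ or $\rho_\Pi$. Then there is a non-zero $\delta\in\mathbb I$ such that every specialisation with $\delta\neq0$ is spanning.
\end{lem}
\begin{proof}
Consider the associated representation over an algebraic closure of the fraction field of $\mathbb I$. It is irreducible on every subgroup of finite index, because a specialisation is. Its image contains an element of inertia with four multiplicatively independent eigenvalues. So its Zariski closure is $\GL_4$. The span of the $5'$-elements of $G_{K(\zeta)}$ is stable under conjugation, and contains $1$ and a non-scalar, so is $M_4$. Choose $5'$-elements $h_1,\ldots,h_{16}$ giving a basis, and take $\delta=\det(\tr h_ih_j)$.
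\end{proof}

Apply this to a component of $\TT^1_\emptyset$ through $\Pi$. Its classical points are dense, so we may replace $\Pi$ by one for which $\rho_\Pi$ is ordinary and spanning.

Now let $R=R_\emptyset\otimes_BB^1$, and let $x$ be the point given by $\rho$. We claim that $R$ is formally smooth over $\Lambda$ at $x$. By (L) and (D1), every component of $R$ has dimension at least $\dim\Lambda+16|S|$. So it suffices to show that the relative tangent space at $x$ consists only of the $16|S|$ framing directions.

The inertial characters at $x$ are distinct, so the flags extend uniquely along a relative tangent vector, with constant inertial characters. The resulting self-extension of $\rho$ is ordinary, hence de Rham \cite[Proposition 1.28]{Ne}. Its class lies in $H^1_g(K^+,\ad\,\rho)$, which by purity is the Bloch-Kato group $H^1_f(K^+,\ad\,\rho)$.

Newton and Thorne \cite[Theorem A]{NT} prove that this group vanishes for an automorphic representation whose image on $G_{K(\mu_{p^\infty})}$ is enormous. That condition holds if the identity component of the Zariski closure acts irreducibly and contains regular semisimple elements \cite[\S 2]{NT}. For $\rho$, over any finite extension, this component is $\Sp_4$ or $\Sym^3\SL_2$. By \cite{PT} and Proposition \ref{image}(3), $\rho$ is automorphic over some CM extension of $K$. Restriction is injective on $H^1$ in characteristic $0$, so the claim follows.

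By the implicit function theorem, there is a small polydisc $\mathcal U$ about the weight of $\rho$, and a $\Lambda$-algebra map $R\to\OOO(\mathcal U)$ specialising to $x$ at the centre. Dominant algebraic weights, twisted by the finite order part of the weight of $\rho$, are Zariski dense in $\mathcal U$. By Lemma \ref{generic}, so are those among them at which the representation is spanning. At each of these it is automorphic, by Theorem \ref{lift}, so its determinant comes from $\TT^1_\emptyset$, by (A3). This is a Zariski closed condition, so it holds at $x$. By (A3) again, $\rho$ is automorphic.

\subsection{The paramodular form}
By soluble descent, $V$ is attached to a self-dual cuspidal automorphic representation $\Pi_t$ of $\GL_4/\Q$. Its archimedean parameter is the sum of those of the discrete series of weights $2$ and $4$. This is symplectic and not orthogonal, so $\Pi_t$ is of symplectic type.

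By Arthur's classification \cite[Theorem 1.5.2]{Ar}, $\Pi_t$ is the parameter of a packet of general type for $\mathrm{PGSp}_4\simeq\mathrm{SO}_5$, all of whose members are cuspidal automorphic. Take the member that is generic at every finite place, and is the holomorphic discrete series of weight $3$ at infinity. Its finite components have paramodular newvectors, of level equal to the conductor of the parameter \cite{RS}, \cite{Sc}. These give a newform $\FFF_t\in S_3(K(N_t))$ with $\rho_{\FFF_t,5}\simeq V$.

The isomorphism for other $\ell$ follows from the Chebotarev density theorem, and the equality of all Euler factors from local-global compatibility. The level is given by Corollary \ref{cond}, and the irreducibility by Proposition \ref{image}(3). \qed

\begin{thebibliography}{BLGGT}
\bibitem[ACC]{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, Potential automorphy over CM fields, \emph{Ann. of Math.} 197 (2023).
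\bibitem[ANT]{ANT} P. Allen, J. Newton, J. Thorne, Automorphy lifting for residually reducible $l$-adic Galois representations, II, \emph{Compos. Math.} 156 (2020).
\bibitem[Ar]{Ar} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[AC]{AC} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.
\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, Potential automorphy and change of weight, \emph{Ann. of Math.} 179 (2014).
\bibitem[BCGP]{BCGP} G. Boxer, F. Calegari, T. Gee, V. Pilloni, Modularity theorems for abelian surfaces, arXiv:2502.20645.
\bibitem[Ca]{Ca} A. Caraiani, Monodromy and local-global compatibility for $l=p$, \emph{Algebra Number Theory} 8 (2014).
\bibitem[Ch]{Ch} G. Chenevier, The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings, in LMS Lecture Note Ser. 414, 2014.
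\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, \emph{Publ. Math. IH\'ES} 108 (2008).
\bibitem[Cr]{Cr} J. Cremona, \emph{Algorithms for modular elliptic curves}, 2nd ed., Cambridge, 1997.
\bibitem[CSvS]{CSvS} S. Cynk, M. Sch\"utt, D. van Straten, Hilbert modularity of some double octic Calabi-Yau threefolds, \emph{J. Number Theory} 210 (2020).
\bibitem[DPS]{DPS} L. Dieulefait, A. Pacetti, M. Sch\"utt, Modularity of the Consani-Scholten quintic, \emph{Doc. Math.} 17 (2012).
\bibitem[DoT]{DoT} A. Dotto, J. Thorne, On the modularity of residually reducible Galois representations of rank 2, arXiv:2610.41764.
\bibitem[Du]{Du} N. Dummigan, Modularity of a certain ``rank-2 attractor'' Calabi-Yau threefold, arXiv:2602.20188.
\bibitem[DT]{DT} N. Dummigan, G. Tornar\'ia, Residual paramodularity of a certain Calabi-Yau threefold, arXiv:2412.14289.
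\bibitem[FKP]{FKP} N. Fakhruddin, C. Khare, S. Patrikis, Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations, \emph{Duke Math. J.} 170 (2021).
\bibitem[FLS]{FLS} N. Freitas, B. Le Hung, S. Siksek, Elliptic curves over real quadratic fields are modular, \emph{Invent. Math.} 201 (2015).
\bibitem[Gee]{Gee} T. Gee, A modularity lifting theorem for weight two Hilbert modular forms, \emph{Math. Res. Lett.} 13 (2006).
\bibitem[Ger]{Ger} D. Geraghty, Modularity lifting theorems for ordinary Galois representations, \emph{Math. Ann.} 373 (2019).
\bibitem[GvS]{GvS} V. Golyshev, D. van Straten, Congruences via fibered motives, \emph{Pure Appl. Math. Q.} 19 (2023), 233--265.
\bibitem[Ki]{Ki} M. Kisin, Moduli of finite flat group schemes, and modularity, \emph{Ann. of Math.} 170 (2009).
\bibitem[Ne]{Ne} J. Nekov\'a\v r, On $p$-adic height pairings, in Progr. Math. 108, 1993.
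\bibitem[NT]{NT} J. Newton, J. Thorne, Adjoint Selmer groups of automorphic Galois representations of unitary type, \emph{J. Eur. Math. Soc.} 25 (2023).
\bibitem[NT2]{NT2} J. Newton, J. Thorne, Symmetric power functoriality for holomorphic modular forms, \emph{Publ. Math. IH\'ES} 134 (2021).
\bibitem[Pa]{Pa} L. Pan, The Fontaine-Mazur conjecture in the residually reducible case, \emph{J. Amer. Math. Soc.} 35 (2022).
\bibitem[PT]{PT} S. Patrikis, R. Taylor, Automorphy and irreducibility of some $l$-adic representations, \emph{Compos. Math.} 151 (2015).
\bibitem[PY]{PY} C. Poor, D. Yuen, Paramodular cusp forms, \emph{Math. Comp.} 84 (2015).
\bibitem[RS]{RS} B. Roberts, R. Schmidt, \emph{Local newforms for $\mathrm{GSp}(4)$}, Lecture Notes in Math. 1918, 2007.
\bibitem[Sc]{Sc} R. Schmidt, Packet structure and paramodular forms, \emph{Trans. Amer. Math. Soc.} 370 (2018).
\bibitem[SW]{SW} C. Skinner, A. Wiles, Residually reducible representations and modular forms, \emph{Publ. Math. IH\'ES} 89 (1999).
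\bibitem[Ta]{Ta} R. Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, II, \emph{Publ. Math. IH\'ES} 108 (2008).
\bibitem[T1]{T1} J. Thorne, On the automorphy of $l$-adic Galois representations with small residual image, with an appendix by R. Guralnick, F. Herzig, R. Taylor and J. Thorne, \emph{J. Inst. Math. Jussieu} 11 (2012).
\bibitem[T2]{T2} J. Thorne, Automorphy lifting for residually reducible $l$-adic Galois representations, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem[T3]{T3} J. Thorne, A $2$-adic automorphy lifting theorem for unitary groups over CM fields, \emph{Math. Z.} 285 (2017).
\bibitem[T4]{T4} J. Thorne, Towards the Fontaine-Mazur conjecture for $\GL(2)$, arXiv:2608.07186.
\bibitem[WE]{WE} C. Wang-Erickson, Algebraic families of Galois representations and moduli spaces, \emph{Math. Ann.} 371 (2018).
\end{thebibliography}

\end{document}
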